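\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Automorphism groups of solid tori and hyperbolic manifolds]{On the higher homotopy of the automorphism groups of solid tori and hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

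\begin{abstract}
Budney and Gabai proved that $\pi_{n-4}\Homeo(S^1\times D^{n-1})$ is infinitely generated for $n\ge4$. We show that $\pi_{m-1}\Homeo(S^1\times D^{n-1})$ has infinite rank whenever $k(n-3)\le m\le k(n-2)$ for some $k\ge1$. Thus every homotopy group of $\Homeo(S^1\times D^3)$ has infinite rank, and in each dimension $n\ge4$ there are at most finitely many exceptions. The classes are represented by families of diffeomorphisms. The same conclusions hold for orientable finite volume hyperbolic manifolds and orientable closed negatively curved manifolds.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Automorphisms of a manifold are required to fix its boundary pointwise. Our purpose is to prove the following theorem.

\begin{thm}\label{main}
Let $n\ge4$, $k\ge1$ and $k(n-3)\le m\le k(n-2)$. Then the image of
$$\pi_{m-1}\Diff(S^1\times D^{n-1})\longrightarrow\pi_{m-1}\Homeo(S^1\times D^{n-1})$$
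is an abelian group of infinite rank.
\end{thm}

The first case, $m=n-3$, is the main theorem of Budney and Gabai \cite{BG2}; its smooth version is due to Budney--Gabai \cite{BG1} and Watanabe \cite{W2}. We detect the other classes by configuration space integrals of planar graphs whose faces wind around $S^1$ a prescribed number of times. For suitable winding numbers no cycle of such a graph can collapse to a point. This removes the need for framings, and it forces the integrals to vanish on topologically trivial bundles, with no appeal to smoothing theory. Trivalent graphs give the degrees $m=k(n-3)$. The remaining degrees come from the cohomology of the moduli space $\cM_{0,k+2}$ and from rotation of the solid torus.

Consecutive intervals $[k(n-3),k(n-2)]$ omit no integer once $k\ge n-4$, so Theorem \ref{main} has the following consequence.

\begin{thm}\label{almostall}
For $n\ge4$, the groups $\pi_i\Homeo(S^1\times D^{n-1})$ and $\pi_i\Diff(S^1\times D^{n-1})$ have infinite rank for all $i\ge\max\{0,(n-3)(n-4)-1\}$. In particular this holds for all $i\ge0$ when $n=4$, and for all $i\ge1$ when $n=5$.
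\end{thm}

In high dimensions, infinitely generated torsion in low degrees goes back to Hatcher and Wagoner \cite{HW}; see also Bustamante and Randal-Williams \cite{BRW}. For $n\ge6$, Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LM} computed the rational homotopy groups in both categories up to the first degree in which they are infinite dimensional. That degree is $n-4$ for even $n$ and $n-5$ for odd $n$, so Theorem \ref{main} does not list every degree of infinite rank. Irikura \cite{Ir} uses hairy graphs to find infinite dimensional rational homotopy groups of spaces of smooth long knots of codimension two. The unknot component of that space is the homotopy fibre of $B\Diff(S^1\times D^{n-1})\to B\Diff(D^n)$, and we claim no priority for the smooth statements that follow from this. In dimension four, the topological results of Lin--Xie--Zhang \cite{LXZ} and Cha \cite{Cha} treat $\pi_0$ for further classes of manifolds. To our knowledge, infinite rank was not previously known for any $\pi_i\Homeo(S^1\times D^3)$ with $i\ge1$, nor for all sufficiently high homotopy groups of $\Homeo(S^1\times D^{n-1})$ in any dimension.

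\begin{thm}\label{hyperbolic}
Let $N$ be an orientable $n$-manifold which is either complete hyperbolic of finite volume, or closed with negative sectional curvature. For $n$ and $m$ as in Theorem \ref{main}, $\pi_{m-1}\Diff_0(N)$ contains a free abelian group of infinite rank that injects into $\pi_{m-1}\Homeo_0(N)$. If $n=4$ this holds in every degree.
\end{thm}

The subscript $0$ refers to automorphisms homotopic to the identity. Farrell and Jones \cite{FJ} found infinitely generated mapping class groups of hyperbolic manifolds for $n\ge11$. The case $m=n-3$ of Theorem \ref{hyperbolic} is in \cite{BG2} for hyperbolic manifolds, and in Niu \cite{Niu} for closed negatively curved $4$-manifolds.

Section \ref{surgery} constructs our bundles, Section \ref{invariant} defines the invariants, and Section \ref{compute} evaluates them. Theorem \ref{main} is proved in Section \ref{homeo} and Theorem \ref{hyperbolic} in Section \ref{hyp}. Several of the tools are adapted from earlier work. The surgeries are a form of Watanabe's families \cite{W1,W2} of Goussarov--Habiro claspers \cite{Hab}; Botvinnik and Watanabe \cite{BW} study families for graphs of higher valence in the disc. The integrals are equivariant versions of Kontsevich's \cite{K2}, in the spirit of March\'e, Lescop \cite{L2} and Watanabe \cite{W2}, and graphs carrying a cohomology class appear in Garoufalidis--Rozansky \cite{GR}. The evaluation follows the localization method of Kuperberg--Thurston \cite{KT} and Lescop \cite{L1}. The dependence of Kontsevich's original integrals on the smooth structure was studied by Lin and Xie \cite{LX}. We prove all the facts about surgeries and integrals that we use.

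\section{Borromean surgeries and necklace bundles}\label{surgery}

Throughout, $n\ge4$ and cohomology has real coefficients unless stated otherwise. Let $\bt$ be the first coordinate vector of $\R^n$, call $\R\bt$ the \emph{axis}, and put $M=\R^n/\Z\bt=S^1\times\R^{n-1}$. Let $\cG$ be the group of diffeomorphisms of $M$ that are the identity outside $S^1\times D^{n-1}$. It is a subgroup of $\Diff(S^1\times D^{n-1})$, and $\pi_0\cG$ is abelian because supports can be shrunk and moved apart.

We start with the model for a single surgery. Fix $q\in\{1,n-2\}$. If $q=1$, let $P^-\subset\R^{n-1}$ be the unit ball, and obtain $P\subset\R^{n-1}$ by attaching two $1$-handles. If $q=n-2$, let $P^-$ be the unit ball with a small round hole removed away from the origin, and obtain $P$ by attaching one $1$-handle to the unit sphere. In both cases $P\simeq S^1\vee S^q$. Let $K=S^{q-1}$, with base point $*$, oriented as the boundary of a disc; the two points of $S^0$ thus have opposite signs. Choose a smooth map
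$$c:K\times I\to\Int P$$
which is $0$ near $(\{*\}\times I)\cup(K\times\partial I)$ and represents the Whitehead product of the two spheres in $\pi_qP$. For $q=1$ this is the commutator. For small $\delta>0$ put
$$W=I\times P,\qquad \cV=\{(b,s,p)\in K\times W:\ |p-c(b,s)|\ge\delta\}.$$
Then $\cV\to K$ is a bundle, and we write $V\subset W$ for its fibre over $*$. Put $W^-=I\times P^-$ and $V^-=V\cap W^-$. The reduced homology of $V\simeq S^1\vee S^q\vee S^{n-2}$ has a basis of spheres $\ell^1,\ell^2,\ell^3$, the \emph{leaves}. Here $\ell^1$ runs over a $1$-handle, $\ell^2$ runs over the other handle or surrounds the hole, and $\ell^3$ is the sphere $|p|=\delta$ in a slice $s=\mathrm{const}$.

Let $A\subset\cV$ be the union of $V$ and the fibrewise boundary, and let $\cV^\circ=\cV\setminus A$. This is a bundle over $(K\setminus\{*\})\times\Int I\cong\R^q$, so $\cV^\circ\simeq V$. Define a fibrewise embedding $r$ from a neighbourhood of $A$ to $V$ by $r(b,s,p)=(s,p-c(b,s))$ near $|p-c|=\delta$, and by $r(b,s,p)=(s,p)$ near the rest of $A$.

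Given an embedding of $V$ in an $n$-manifold $X$, \emph{surgery on $V$} replaces $K\times V\subset K\times X$ by $\cV$, glued in using $r$. If the embedding extends to $W$, the surgery can be \emph{undone}: there is a fibrewise diffeomorphism $\psi$ from the surgered family to $K\times X$. It is the inclusion on $\cV$, the translation $p\mapsto p+c(b,s)$ on $K\times(W\setminus V)$, and the identity outside $W$. For $b$ near $*$ the surgery does nothing and $\psi$ is the identity.

Call a differential form on $\cV$ \emph{local} if near $A$ it is the pull-back by $r$ of a form on $V$. There is an exact sequence
\begin{equation}\label{ses}
0\to\Omega_c^*(\cV^\circ)\to\Omega^*_\loc(\cV)\to\Omega^*(V)\to0 .
\end{equation}
On a product $S\times\cV_1\times\dots\times\cV_p$, with $S$ a disjoint union of Euclidean spaces, a form is local if it satisfies this condition in each variable $\cV_i$ separately. Applying \eqref{ses} one variable at a time, the K\"unneth theorem and the five lemma show that the compactly supported local forms have cohomology
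$$H_c^*(S)\otimes H^*_\loc(\cV_1)\otimes\dots\otimes H^*_\loc(\cV_p).$$
Such forms satisfy $\int d\xi=0$. Indeed, on each boundary face $\xi$ is pulled back along the projection that forgets some $K_i$, so its integral there vanishes, by degree if $\dim K_i>0$ and by cancellation if $K_i=S^0$.

\begin{prop}\label{eta}
There are closed local forms $\eta_1,\eta_2,\eta_3$ on $\cV$, of degrees $1,q,n-2$, whose restrictions to $V$ are dual to the leaves, and such that $\int_\cV\eta_1\eta_2\eta_3=\pm1$.
\end{prop}

\begin{proof}
Choose a homotopy equivalence $f:P\to S^1\vee S^q\subset S^1\times S^q$, smooth as a map to the product, that sends a neighbourhood of $0$ to the wedge point. Let $\alpha_1,\alpha_2$ be the pull-backs of unit volume forms on the factors, so that $\alpha_1\alpha_2=0$. Regard them as forms on $K\times W$. For small $\delta$, their restrictions to the tube $|p-c|\le2\delta$ have compact support over $\R^q$. As $c$ is null-homologous, on this tube $\alpha_i=d\beta_i$, where $\beta_i$ also has compact support over $\R^q$. Let $\chi$ be a function supported in $|p-c|<2\delta$ and equal to $1$ near $|p-c|\le\delta$. Then
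$$\eta_i=\alpha_i-d(\chi\beta_i),\qquad i=1,2,$$
is closed on $K\times W$, vanishes near $|p-c|\le\delta$, and is local on $\cV$.

Let $\theta$ be an $(n-2)$-form on $\R^{n-1}$ such that $d\theta$ has integral $1$ and support in $|p|<\delta$. Let $P_0\subset P$ be the complement of an open collar that misses the image of $c$, and let $P_1$ be a thinner closed collar. For small $\delta$ the form $\theta(p-p')$ is closed for $(p',p)\in P_0\times P_1$. Hence $\theta(p-c)-\theta(p)$ is a closed, compactly supported form on $\R^q\times P_1$. It integrates to zero on the product of $\R^q$ with any cycle, because $c$ is null-homologous in $P_0$. So it equals $d\zeta$ with $\zeta$ compactly supported. With $\chi'$ a cut-off function on the collar $P_1$, equal to $1$ near $\partial P$, put
$$\eta_3=\theta(p-c)-d(\chi'\zeta).$$
This is closed and local on $\cV$. On $K\times W$, $d\eta_3$ is a Thom form of the graph of $c$.

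The form $\mu=-\chi\beta_1\eta_2+\chi\alpha_1\beta_2$ vanishes near $K\times\partial W$, satisfies $d\mu=\eta_1\eta_2$, and equals the closed form $\alpha_1\beta_2$ on the support of $d\eta_3$. Therefore
$$\int_\cV\eta_1\eta_2\eta_3=\int_{K\times W}d\mu\wedge\eta_3=\pm\int_{K\times W}\mu\wedge d\eta_3=\pm\int_{S^q}c^*\alpha_1\wedge\beta_2,$$
where $S^q$ is the one-point compactification of $\R^q$ and $\beta_2$ is restricted to the graph of $c$. Since $c^*\alpha_1$ is exact, $\beta_2$ may be replaced by any primitive of $c^*\alpha_2$. Now $fc$ is homotopic to the attaching map of the top cell of $S^1\times S^q$, and Stokes' theorem on that cell gives the value $\pm1$.
\end{proof}

By \eqref{ses} and Proposition \ref{eta}, $H_c^*(\cV^\circ)$ injects into $H^*_\loc(\cV)$. Writing $J$ for its image,
\begin{equation}\label{split}
H^*_\loc(\cV)=\langle1,\eta_1,\eta_2,\eta_3\rangle\oplus J .
\end{equation}

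\begin{lem}\label{three}
Suppose that a product of at least three classes of positive degree, each of which is some $\eta_i$ or lies in $J$, has nonzero integral over $\cV$. Then it has exactly three factors, none of them in $J$. If $q=n-2$, exactly one factor is $\eta_1$.
\end{lem}

\begin{proof}
Products of positive degree classes vanish in $H^*(\cV^\circ)$, since $\cV^\circ$ is homotopy equivalent to a wedge of spheres. So no factor lies in $J$. A $1$-form cannot be repeated, so a nonzero product of four $\eta$'s has degree at least $1+q+2(n-2)>\dim\cV$. Finally, if $q=n-2$ then $3(n-2)>\dim\cV$.
\end{proof}

We now arrange several surgeries in $M$. Fix $0\le j\le k-1$ and put $k_0=k-j$. The \emph{necklace} $\Lambda$ is the trivalent graph with vertex set $\Z/2k_0$, an edge $e_v$ from $v$ to $v+1$ for every $v$, and a second edge $e_v'$ from $v$ to $v+1$ for every odd $v$. We use $2k_0+j$ copies of the model, called \emph{pieces}, indexed by the vertices of $\Lambda$ and by further symbols $\tau_1,\dots,\tau_j$. The odd vertices have $q=1$ and all other pieces have $q=n-2$. Divide $S^1\times\Int D^{n-1}$ by $j$ concentric hypersurfaces $S^1\times S^{n-2}$ into open \emph{shells} $\Sigma_0,\dots,\Sigma_j$, numbered outwards, so that $\Sigma_0$ is a solid torus.

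\begin{prop}\label{embed}
Given an integral $1$-cochain $\rho_0$ on $\Lambda$ and nonzero integers $d_1,\dots,d_j$, there are embeddings $W_v\to S^1\times\Int D^{n-1}$, with chosen lifts to $\R^n$, that have the following properties.
\begin{itemize}
\item[(a)] The $V_v$ are pairwise disjoint. For vertices $v,w$ of $\Lambda$, the set $W_v$ lies in $\Sigma_0$, misses $V_w$ unless $w\in\{v-1,v\}$, and misses $W_w$ unless $w\in\{v-1,v,v+1\}$.
\item[(b)] $V_{\tau_i}\subset\Sigma_i$, and $W_{\tau_i}$ misses the shells outside $\Sigma_i$. The projection $\Sigma_i\to S^{n-2}$ has degree $0$ on $\ell^2_{\tau_i}$ and degree $\pm1$ on $\ell^3_{\tau_i}$.
\item[(c)] Up to translation, the only nonzero linking numbers between leaves of distinct lifts of pieces in the same shell are
$$\lk(\ell^1_v,\ell^3_{v+1}+\rho_0(e_v)\bt),\qquad \lk(\ell^2_v,\ell^2_{v+1}+\rho_0(e'_v)\bt)\ \ (v\text{ odd}),\qquad \lk(\ell^1_{\tau_i},\ell^2_{\tau_i}+d_i\bt),$$
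and these are $\pm1$.
\end{itemize}
\end{prop}

\begin{proof}
Place the $W_v$, for $v$ a vertex, in disjoint balls $D_v\subset\Sigma_0$. The circle leaves of $v$ are paired in (c) with the $(n-2)$-dimensional leaves of $v+1$. For each such pair, Alexander duality gives a loop in $D_{v+1}\setminus V^-_{v+1}$ that links the relevant leaf once and links no other leaf of $V^-_{v+1}$. Band-sum the core of the corresponding $1$-handle of $W_v$ with this loop. Choose the band to miss $W_v^-$, $V^-_{v+1}$ and the remaining balls, and to lift to a band ending in the prescribed translate of $D_{v+1}$. By general position the new cores are disjoint. Re-embed the $1$-handles as thin neighbourhoods of them.

Embed $W_{\tau_i}$ by $(s,p)\mapsto(s/2,\varphi(p))$, where $\varphi$ is a radial self-embedding of $\R^{n-1}$ such that $S^1\times\varphi(\{|p|\ge\delta\})\subset\Sigma_i$. This gives (b). A loop that passes through the hole and returns outside $W^-_{\tau_i}$ links $\ell^2_{\tau_i}$ once and does not link $\ell^3_{\tau_i}$. Band-sum the $1$-handle with this loop inside $\Sigma_i\setminus W^-_{\tau_i}$, along a band that winds $d_i$ times around $S^1$.
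\end{proof}

Let $\varepsilon\in\{0,1\}$. Rotate the piece $\tau_i$ along $S^1$ by an angle $\theta_i\in\R/\Z$ and, if $\varepsilon=1$, rotate all the pieces together by a further angle $\theta_0$. The $V_v$ stay disjoint. Surgery on all of them produces the \emph{necklace bundle} $E\to B=B'\times B_0$, where
$$B'=(S^1)^{\varepsilon}\times\prod_{i=1}^j(S^1\times K_{\tau_i}),\qquad B_0=\prod_{v\in\Z/2k_0}K_v .$$
The dimension of $B$ is
\begin{equation}\label{m}
m=k(n-3)+j+\varepsilon ,
\end{equation}
and every $m$ in Theorem \ref{main} has this form. From now on $k,j,\varepsilon$ and $m$ are fixed. Let $Y\subset B_0$ be the set where some coordinate is the base point.

\begin{prop}\label{brunnian}
The necklace bundle is an $M$-bundle with structure group $\cG$, and it is trivial over a neighbourhood of $B'\times Y$.
\end{prop}

\begin{proof}
Suppose $b_v$ is near $*$, so that the surgery at $v$ is absent. By Proposition \ref{embed}(a), $W_{v+1}$ meets none of the other surgeries, so the surgery at $v+1$ can be undone. The same then holds for $v+2$, and so on around the necklace. Suppose that $b_w$ is also near $*$. Then $v$ and $w$ cut the necklace into two strings, and the diffeomorphisms undoing the two strings have disjoint supports. So starting at $v$ and starting at $w$ give the same result. This undoes all the surgeries in $\Sigma_0$ over a neighbourhood of $B'\times Y$. By Proposition \ref{embed}(b) we can then undo $\tau_1,\dots,\tau_j$, in that order. Every component of $B$ meets $B'\times Y$, so each fibre is diffeomorphic to $M$ relative to the outside of $S^1\times D^{n-1}$.
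\end{proof}

\section{Planar graphs and the invariants $Z_{\gamma,a}$}\label{invariant}

A \emph{planar graph} will mean a connected graph in the oriented $2$-sphere, with all valences at least $3$ and with $k+2$ numbered faces, up to orientation-preserving homeomorphism. Loops and multiple edges are allowed. A planar graph has no nontrivial automorphism, since a periodic orientation-preserving homeomorphism of $S^2$ with three fixed points is the identity.

We use the following consequence of Strebel's theorem \cite[\S2]{K1}, \cite{Lo}: the space $\cM$ of planar graphs with positive edge lengths is homeomorphic to $\cM_{0,k+2}\times\R_+^{k+2}$, the faces corresponding to the marked points. So $\cM$ is an oriented $3k$-manifold divided into finitely many open cells, one for each planar graph. Its Borel--Moore chain complex is generated by planar graphs with their edges ordered up to sign, and the differential is the alternating sum of the contractions of non-loop edges. Cells of codimension $j$ correspond to graphs with $3k-j$ edges and $2k-j$ vertices.

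Embed $\Lambda$ in $S^2$ and call its faces $F_0,\dots,F_{k_0+1}$. Put $L_0=\partial F_0$, and draw concentric circles $L_1,\dots,L_j$ in $F_0$, numbered inwards and oriented like $L_0$. They divide $F_0$ into regions $F'_0,\dots,F'_j$ with $\partial F'_i=L_i-L_{i+1}$, where $L_{j+1}=0$. For $1\le i\le j$, join a point of $L_{i-1}$, the \emph{foot}, to a point of $L_i$ by an edge across $F'_{i-1}$. We obtain a planar graph with the $k+2$ faces $F_1,\dots,F_{k_0+1},F'_0,\dots,F'_j$. Let $\cN$ be the set of those graphs of this form that have $3k-j$ edges. In these, the first foot is a vertex of $\Lambda$ and each later foot is the end of the preceding edge. If $j=0$ then $\cN=\{\Lambda\}$.

\begin{lem}\label{cycle}
There is an integral cycle $\gamma=\sum\gamma_\Gamma\Gamma$ of graphs with $3k-j$ edges for which $\sum_{\Gamma\in\cN}\gamma_\Gamma$ is odd.
\end{lem}

\begin{proof}
Let $U\subset\cM$ consist of all metric graphs of the form just described. It is a union of cells. The lengths of the edges of $\Lambda$, of the circles and of the joining edges, together with the positions of the feet, identify $U$ with $\R_+^{3k-j}\times(S^1)^j$. Here $L_0$ is parametrized so that its vertices have fixed angles, and the angle on $L_i$ is measured from the end of the $i$th joining edge. By invariance of domain $U$ is open. Its cells of dimension $3k-j$ are those of $\cN$, and each has the form $\R_+^{3k-j}\times\{\mathrm{pt}\}$.

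Normalize the marked points of $F_1,F_2,F'_j$ to be $\infty,1,0$. The marked points $z_0,\dots,z_{j-1}$ of $F'_0,\dots,F'_{j-1}$ then define a map $\cM\to(\mathbb C^*)^j$. Moving a foot once around $L_i$ is a Dehn twist along a curve that encloses $F'_i,\dots,F'_j$. It makes $z_i,\dots,z_{j-1}$ wind once around $0$, and the other coordinates not at all. The resulting matrix is unitriangular up to signs, so $U\to(\mathbb C^*)^j$ is a homotopy equivalence.

Let $\gamma$ be Poincar\'e dual to the pull-back of a generator of $H^j((\mathbb C^*)^j;\Z)$. Its restriction to $U$ generates $H^{BM}_{3k-j}(U;\Z)\cong\Z$. Thus $\sum_{\Gamma\in\cN}\pm\gamma_\Gamma=1$.
\end{proof}

An \emph{admissible weight} $a$ assigns an integer to each of the $k+2$ faces, so that the total is zero and no proper nonempty subset has sum zero. On a planar graph it determines an integral $1$-cochain $\rho$, unique up to coboundary, with $\rho(\partial F)=a(F)$ for every face $F$. By the Jordan curve theorem,
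\begin{equation}\label{nonzero}
\rho\text{ is nonzero on every embedded cycle.}
\end{equation}

Let $E\to B$ be any smooth $M$-bundle with structure group $\cG$ over a compact oriented manifold. Elements of $\cG$ lift canonically to $\R^n$, so there is an associated $\R^n$-bundle $\tilde E$, trivialized outside $\R\times D^{n-1}$. We write its deck transformations as $x\mapsto x+s\bt$. Blow up the diagonal of $\tilde E\times_B\tilde E$, replacing it by the sphere bundle of directions from the first point to the second. Let $C(E)$ be the quotient of the result by the diagonal action of $\Z$.

For a planar graph $\Gamma$ with oriented edges, a point of $C_\Gamma(E)$ consists of points $x_v$ in one fibre of $\tilde E$, one for each vertex, and for each edge $e$ from $e^-$ to $e^+$ a point of the blow-up over $(x_{e^-},x_{e^+}+\rho(e)\bt)$. These data are taken modulo simultaneous translation by $\Z$. Each edge gives a map $p_e:C_\Gamma(E)\to C(E)$. Changing $\rho$ by a coboundary only translates the individual $x_v$.

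By \eqref{nonzero}, the edges whose two points coincide always form a forest, so the differences along them are part of a local coordinate system. Hence $C_\Gamma(E)$ is a manifold with corners. It has one boundary face for each non-loop edge $e$, which is an $S^{n-1}$-bundle over $C_{\Gamma/e}(E)$, and the rest of its boundary lies over $\partial B$.

A \emph{labelled graph} is a planar graph with $3k-j$ edges which are oriented and numbered from $1$ to $3k-j$. We identify an edge with its number.

\begin{lem}\label{directions}
For each admissible weight there are closed discs $O_1,\dots,O_{3k-j}\subset S^{n-1}\setminus\{\pm\bt\}$ such that no labelled graph admits either of the following.
\begin{itemize}
\item[(i)] A nonempty set $T$ of vertices, joined to its complement by at most two edges, and points $y_v\in\R^n$ for $v\in T$, with $y_{e^+}+\rho(e)\bt-y_{e^-}\in[0,\infty)\cdot O_e$ for every edge with both ends in $T$.
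\item[(ii)] A partition of the vertices into at least two blocks, placed at distinct points of $\R^n$, such that every block off the axis is joined to the others by at least three edges, and every edge $e$ between different blocks has direction in $O_e$.
\end{itemize}
\end{lem}

\begin{proof}
There are finitely many combinatorial types of such data. It suffices to show that for each type the possible tuples of directions are nowhere dense in $(S^{n-1})^{3k-j}$.

In (i), the edges whose vector is zero form a forest, so a small perturbation of the $y_v$ gives them any prescribed directions. The tuples therefore lie in the closure of the image of a semialgebraic map, defined on an open subset of $(\R^n)^T/\R^n$. At least $(3|T|-2)/2$ edges have both ends in $T$, and
$$(n-1)\tfrac{3|T|-2}{2}-n(|T|-1)=\tfrac{(n-3)|T|}{2}+1>0 .$$
In (ii), suppose there are $f$ blocks off the axis and $f'$ on it. The positions depend on $nf+f'$ parameters. At least $(3f+f')/2$ edges join different blocks, and $(n-1)(3f+f')/2>nf+f'$ as $n\ge4$. In both cases we obtain a semialgebraic set of positive codimension.
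\end{proof}

Fix such discs. A \emph{comparison map} is a continuous $\Z$-equivariant map $h:\tilde E\to\R^n$ that agrees with the trivialization beyond some distance from the axis. Smooth ones exist, and extend from $\partial B$, by partitions of unity. The formula
$$g_h(x,y)=\frac{h(y)-h(x)}{|h(y)-h(x)|}$$
defines a map to $S^{n-1}$ on the complement of a compact subset of $C(E)$. Far from the axis it extends over the boundary of $C(E)$ as the recorded direction.

\begin{lem}\label{compact}
Let $h$ be a comparison map and let $Q\subset C(E)$ be a compact set outside which $g_h$ is defined. For a labelled graph $\Gamma$, the set
$$\{\bx\in C_\Gamma(E):\ \text{for every edge }e,\ \ p_e(\bx)\in Q\ \text{ or }\ g_h(p_e(\bx))\in O_e\}$$
has compact closure.
\end{lem}

\begin{proof}
Choose $R$ so that if $h(x)$ is farther than $R$ from the axis, then $h$ is the trivialization near $x$, and $x$ belongs to no pair in $Q$. For $\bx$ in the set above put $y_v=h(x_v)$. By Lemma \ref{directions}(i), every nonempty set of vertices joined to its complement by at most two edges contains a $v$ with $y_v$ within $R$ of the axis.

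Suppose a sequence in our set leaves every compact set. Apply the preceding remark to the set of all vertices. After translating by $\Z$ and passing to a subsequence, some $y_v$ stays bounded. As $h$ is proper, $D=\max_v|y_v|$ tends to infinity. We may assume that every $y_v/D$ converges. The limits are not all equal; partition the vertices according to their limits. By the same remark, a block whose limit is off the axis is joined to the others by at least three edges. An edge $e$ between different blocks eventually leaves $Q$, so its limiting direction lies in $O_e$. This contradicts Lemma \ref{directions}(ii).
\end{proof}

Fix $(n-1)$-forms $\lambda_e$ on $S^{n-1}$ with integral $1$ and support in $\Int O_e$. \emph{Propagators} for $E$ consist of a smooth comparison map $h$ and closed forms $\omega_e$ on $C(E)$ equal to $g_h^*\lambda_e$ outside a compact set. The fibre $M\times S^{n-1}\times[0,\infty)$ of $C(E)\to B$ has no compactly supported cohomology. The same therefore holds for $C(E)$ and for its part over $\Int B$. So propagators exist, and propagators over $\partial B$ extend over $B$. Each $\omega_e$ has integral $1$ on every sphere of directions in the boundary of $C(E)$, because this is true far from the axis.

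An ordering of the vertices of $\Gamma$ orients $C_\Gamma(E)$. We choose it so that the exact sequence
\begin{equation}\label{torsion}
0\to H_1(\Gamma)\to C_1(\Gamma)\to C_0(\Gamma)\to\R\to0
\end{equation}
has positive torsion. The bases are the boundaries of all faces but the last, the numbered oriented edges, the ordered vertices, and $1$. For a cycle $\gamma$, let $\gamma_\Gamma$ be the coefficient of $\Gamma$ with its edges ordered by their numbers. A permutation of the vertices changes the orientation by the $n$th power of its sign. Hence:
\begin{equation}\label{signs}
\parbox{0.85\textwidth}{interchanging the numbers of two edges multiplies $\gamma_\Gamma[C_\Gamma(E)]$ by $(-1)^{n-1}$, and reversing an edge multiplies it by $(-1)^n$.}
\end{equation}
Finally, define a closed $1$-form on $C_\Gamma(E)$ by
$$\vartheta_\Gamma=\frac1{2k}\sum_v(\val(v)-2)\,d\langle h(x_v),\bt\rangle .$$
The numbers $\val(v)-2$ sum to $2k$, and they add when an edge is contracted. So on the boundary face of $e$ this form is the pull-back of $\vartheta_{\Gamma/e}$.

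\begin{defn}
Let $\gamma$ be a cycle of graphs with $3k-j$ edges and let $a$ be an admissible weight. For $B$ closed and of dimension $m$, put
$$Z_{\gamma,a}(E)=\frac{1}{2^{3k-j}(3k-j)!}\sum_{\Gamma\text{ labelled}}\gamma_\Gamma\int_{C_\Gamma(E)}\vartheta_\Gamma^{\,\varepsilon}\wedge\bigwedge_{e=1}^{3k-j}p_e^*\omega_e .$$
\end{defn}

By \eqref{m} the integrand has top degree, and by Lemma \ref{compact} it has compact support.

\begin{prop}\label{bordism}
$Z_{\gamma,a}$ is independent of the propagators and defines a homomorphism $\Omega^{SO}_m(B\cG)\to\R$. It vanishes on bundles pulled back from a closed manifold of dimension less than $m$. Under pull-back by a map to $S^m$ it is multiplied by the degree.
\end{prop}

\begin{proof}
Let $E$ be a bundle over a compact oriented $(m+1)$-manifold, and extend given propagators from its boundary. By Lemma \ref{compact} and Stokes' theorem, the first assertion follows if the boundary faces of the edges contribute zero in total.

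Fix a number $e$ and a planar graph $\Gamma'$ whose oriented edges carry the other numbers. Consider the labelled graphs with $\Gamma/e=\Gamma'$. On the face of $e$, every factor of the integrand except $\omega_e$ is pulled back from $C_{\Gamma'}(E)$, and $\omega_e$ integrates to $1$ along the fibres. So the face contributes $\pm\gamma_\Gamma$ times an integral over $C_{\Gamma'}(E)$ that does not depend on $\Gamma$.

The sign does not depend on $\Gamma$ either. To see this, list the vertices of $\Gamma$ as $e^+$ followed by the ordered vertices of $\Gamma'$, with $e^-$ in place of the contracted vertex. Replacing $e^+$ by the difference $e^+-e^-$ changes neither the torsion nor the orientation. The sequence \eqref{torsion} for $\Gamma'$ is the quotient of that for $\Gamma$ by $\langle e\rangle\to\langle e^+-e^-\rangle$, so the two torsions differ by a sign depending only on the number $e$. The boundary orientation given by this list differs from the bundle orientation over $C_{\Gamma'}(E)$ by a universal sign.

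The sum of these $\gamma_\Gamma$ is $\pm2$ times the coefficient of $\Gamma'$ in $\partial\gamma$, the factor $2$ coming from the orientations of $e$. It is therefore zero. The last two assertions follow by pulling back propagators.
\end{proof}

\section{$\pi_{m-1}\Diff(S^1\times D^{n-1})$ and the bundles $E_\nu$}\label{compute}

For $\nu\ge0$, assign to the $k+1$ cycles
\begin{equation}\label{basis}
\partial F_1,\dots,\partial F_{k_0+1},\ L_1,\dots,L_j
\end{equation}
the values $3^{(k+1)\nu+1},\dots,3^{(k+1)\nu+k+1}$. The first $k_0+1$ values define a cochain $\rho_0$ on $\Lambda$, up to coboundary, and we call the others $d_1,\dots,d_j$. Let $E_\nu$ be the resulting necklace bundle. Evaluating on the boundaries of $F_1,\dots,F_{k_0+1},F'_0,\dots,F'_j$ gives a weight $a_\nu$. The boundary of a proper nonempty union of these faces is a nonzero combination of \eqref{basis} with coefficients in $\{0,\pm1\}$. Such a combination of distinct powers of $3$ is determined by its value, so $a_\nu$ is admissible. Put $Z_\nu=Z_{\gamma,a_\nu}$, with $\gamma$ as in Lemma \ref{cycle}.

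\begin{thm}\label{smooth}
$Z_\nu(E_{\nu'})$ is an odd integer if $\nu=\nu'$ and is zero otherwise. There are classes $\sigma_{\nu'}\in\pi_mB\cG=\pi_{m-1}\cG$ on which the $Z_\nu$ take the same values.
\end{thm}

The proof uses propagators adapted to the surgeries. Until the last two paragraphs of this section we assume $\varepsilon=0$, and $E$ denotes a necklace bundle. A fibre of $\tilde E$ is obtained from $\R^n$ by surgery on the copies $V_v+s\bt$, where $s\in\Z$ if $v$ is a vertex of $\Lambda$ and $s\in\theta_i+\Z$ if $v=\tau_i$. Let $S_{vw}$ be the set of possible displacements between distinct copies of $v$ and $w$. It is $\R$ for pieces in different shells, $\Z$ for different pieces in the same shell, and $\Z\setminus\{0\}$ if $v=w$.

For each piece choose a smooth map $\cV_v\to\R^n$ that equals $r$ near $A_v$. The translates of these maps, with the identity elsewhere, define a comparison map $h$. Let $\lambda$ be one of the forms $\lambda_e$.

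\begin{lem}\label{localprop}
There is a closed form $\omega$ on $C(E)$, equal to $g_h^*\lambda$ outside a compact set, with the following properties.
\begin{itemize}
\item[(a)] Where neither point lies in a copy of $\cV_v$, the form $\omega$ is pulled back along the projection that forgets $K_v$.
\item[(b)] Where the points lie in distinct copies $\cV_v+s_1\bt$ and $\cV_w+s_2\bt$, the form $\omega$ is pulled back from a closed, compactly supported local form $\omega_{vw}$ on $S_{vw}\times\cV_v\times\cV_w$, the first coordinate being $s=s_2-s_1$.
\end{itemize}
\end{lem}

\begin{proof}
First perform only the surgery on $V_v\subset\R^n$. This gives a bundle over $K_v$ whose fibres are diffeomorphic to $\R^n$, since $W_v$ is embedded. In its blown-up fibre square, let $U$ be the open set where at least one point lies in $\cV_v^\circ$. The form $g_h^*\lambda$ is defined outside a compact subset of $U$. Cut it off to get a global form $\xi$ with $d\xi\in\Omega_c^n(U)$. We claim that $[d\xi]=0$ in $H^n_c(U)$.

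The open subset of $U$ where the second point lies in $\cV_v^\circ$ is a bundle over $\cV_v^\circ$ with fibre $S^{n-1}\times[0,\infty)$, so it has no compactly supported cohomology. Its complement in $U$ is $\cV^\circ_v\times X$, where $X=\R^n\setminus\Int V_v$. Thus
$$H^*_c(U)\cong H_c^*(\cV_v^\circ)\otimes H_c^*(X).$$
Since $H^0_c(\cV^\circ_v)=0$, only the groups $H^i_c(X)$ with $i<n$ matter. Such a group injects into $H^{i+1}_c(\Int V_v)=H^{i+1}(\R^n,X)$ by a map that factors through $H^i(X)$. Its elements are therefore detected by compact cycles $z$ in $\Int X$. For such a cycle, $\int_z\xi$ is a local form on $\cV_v$ with differential $\pm\int_zd\xi$. As $H^*_c(\cV_v^\circ)$ injects into $H^*_\loc(\cV_v)$, the class of $\int_zd\xi$ vanishes. This proves the claim. Subtracting a primitive from $\xi$, we obtain a closed form $\omega_v$ equal to $g_h^*\lambda$ outside a compact subset of $U$.

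Next consider points $(s,x,y)\in S_{vw}\times\cV_v\times\cV_w$. For $y$ near $A_w$ take the pull-back of $\omega_v$ by $(x,r(y)+s\bt)$. For $x$ near $A_v$ take the pull-back of $\omega_w$ by $(r(x)-s\bt,y)$. When both conditions hold, both forms are the pull-back of $\lambda$ by the direction of $r(y)+s\bt-r(x)$. They vanish for large $|s|$, because $\lambda$ vanishes near $\pm\bt$. Cutting off gives a compactly supported local form whose differential is supported in $S_{vw}\times\cV_v^\circ\times\cV_w^\circ$. The compactly supported cohomology of this open set injects into that of the local forms, by \eqref{split} and the K\"unneth formula. So a correction with compact support in the open set gives a closed form $\omega_{vw}$.

Define $\omega$ by $\omega_{vw}$ where the points lie in two distinct copies, by the translate of $\omega_v$ where they meet exactly one copy, and by $g_h^*\lambda$ where they meet none. By construction these agree near the boundaries of the copies, so $\omega$ is smooth. It is $\Z$-invariant and has the stated properties.
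\end{proof}

Expand $[\omega_{vw}]\in H_c^*(S_{vw})\otimes H^*_\loc(\cV_v)\otimes H^*_\loc(\cV_w)$ using \eqref{split}. Its \emph{principal part} is the sum of the terms with no factor in $J$. This is determined by the restriction to $S_{vw}\times V_v\times V_w$, where $\omega_{vw}$ is the pull-back of $\lambda$ by the direction of $y+s\bt-x$. In particular the principal part does not depend on $\lambda$, and interchanging the two points multiplies it by $(-1)^n$, the degree of the antipodal map.

\begin{lem}\label{classes}
\begin{itemize}
\item[(a)] If $v$ and $w$ lie in the same shell, every term of $[\omega_{vw}]$ has positive degree on both $\cV_v$ and $\cV_w$. The principal part at $s$ is
$$\sum_{\alpha,\beta}\pm\lk(\ell^\alpha_v,\ell^\beta_w+s\bt)\ \eta_\alpha\otimes\eta_\beta,$$
summed over the pairs of leaves with dimensions adding to $n-1$.
\item[(b)] If they lie in different shells, the principal part is the product of an integral generator of $H^1_c(\R)$, the class $\eta_3$ on the outer piece, and the class $1$ on the inner piece.
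\end{itemize}
\end{lem}

\begin{proof}
(a) The formula is the Gauss linking integral. The part of degree zero on $\cV_w$ is the class of $\omega_v$ on $\cV_v\times\{y\}$, for a point $y\notin V_v$. The complement of $V_v$ is connected, so we can move $y$ far out along the axis, where this form vanishes. The other variable is treated in the same way.

(b) The form $\lambda$ represents a generator of the top compactly supported cohomology of $S^{n-1}\setminus\{\pm\bt\}\cong\R\times S^{n-2}$. So we obtain a generator of $H^1_c(\R)$ times the class of the map $V_v\times V_w\to S^{n-2}$ given by the direction of the component of $y-x$ normal to the axis. Move the point of the inner piece linearly to the axis and apply Proposition \ref{embed}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Use the propagators of Lemma \ref{localprop} for $E=E_{\nu'}$. Let $\Gamma$ be a labelled graph, with the cochain $\rho$ given by $a_\nu$. On the part of $C_\Gamma(E)$ where no vertex lies in a copy of $\cV_v$, the integrand is pulled back along the projection that forgets $K_v$. Sorting configurations by the set of pieces they meet, we see that only those meeting every piece contribute. There are $2k_0+j=2k-j$ pieces, which is the number of vertices. So each piece contains exactly one vertex.

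Fix a bijection between vertices and pieces. The corresponding region is
$$\big((\Z^{2k_0}\times\R^j)/\Z\big)\times\prod_v\cV_v,$$
where the coordinate $s_v$ records that the vertex $v$ lies in $\cV_v+s_v\bt$. An edge $e$ from $v$ to $w$ contributes $\omega_{vw}$ at $s=s_w-s_v+\rho(e)$. As $\Gamma$ is connected, a product of compactly supported local forms, one for each edge, has compact support on this region. So the integral depends only on the classes $[\omega_{vw}]$. Expand these, and consider a term with nonzero integral. It puts one class on each half-edge of $\Gamma$.

Each edge between different shells supplies one $1$-form on $\R^j$, and the other edges supply none. So there are exactly $j$ such edges. Each has total degree $n-2>0$ on its two half-edges. By Lemma \ref{classes}(a), the number of half-edges of positive degree is therefore at least
$$2(3k-j)-j=3(2k-j).$$
By Lemma \ref{three} there are at most three at any vertex. So there are exactly three at every vertex, and by the same lemma none lies in $J$. Only principal parts contribute.

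At $\tau_i$ exactly one factor is $\eta_1$. By Lemma \ref{classes} and Proposition \ref{embed}(c), this vertex has exactly one loop, on which $\rho=\pm d_i$, and exactly one edge leading to a shell inside $\Sigma_i$. At a vertex in $\Sigma_0$, the three positive factors come from edges within $\Sigma_0$. The term chosen for such an edge $e$, from $v$ to $w$, specifies an edge $f$ of $\Lambda$, traversed from $v$ to $w$, with $\rho_0(f)=s_w-s_v+\rho(e)$. Two edges specifying the same $f$ would violate \eqref{nonzero}. So these edges form a copy of $\Lambda$ on which $\rho$ is cohomologous to $\rho_0$.

Call a graph an \emph{extension} of $\Lambda$ if it is obtained by adding, for $i=1,\dots,j$ in turn, an oriented loop $L_i$ at a new vertex $\tau_i$ and an edge from $\tau_i$ to some earlier vertex. An extension has \eqref{basis} as a basis of its first homology, and carries the cohomology class defined by $\rho_0$ and the $d_i$. We have shown that a nonzero term gives an isomorphism from $\Gamma$ to an extension that preserves the cohomology classes.

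Conversely, such an isomorphism determines the bijection, the integers $s_v$ up to a common shift, and the term. This term has integral $\pm1$: each vertex gives $\int\eta_1\eta_2\eta_3$, and the $j$ edges between shells form a spanning tree on the set of shells, so the integral over $\R^j$ is $\pm1$. Interchanging two edge numbers or reversing an edge changes the product of principal parts by the signs in \eqref{signs}. So all labellings of a planar graph contribute equally, and
$$Z_\nu(E_{\nu'})=\sum\pm\gamma_\Gamma,$$
summed over unlabelled planar graphs equipped with such an isomorphism.

It remains to list these pairs. The added edges of an extension are bridges, and deleting them merges no faces. What is left is the disjoint union of $\Lambda$ and $j$ circles. Since $\Lambda$ is $2$-connected, every face of every planar embedding of $\Lambda$ is bounded by an embedded cycle. Up to sign, such a cycle is a sum of some of $\partial F_1,\dots,\partial F_{k_0+1}$. So the boundary of each face of $\Gamma$ is a combination of \eqref{basis} with coefficients in $\{0,\pm1\}$. Its value, computed with the powers of $3$ belonging to $\nu'$, must equal its weight under $a_\nu$.

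This is impossible if $\nu\ne\nu'$. If $\nu=\nu'$, it forces the numbered faces to have boundaries $\partial F_i$ and $L_i-L_{i+1}$, as in the definition of $\cN$. Then $\Lambda$ has its original embedding, the circles are nested in order in $F_0$, and the added edge at $\tau_i$ can only lead to $L_{i-1}$. Thus the isomorphism identifies $\Gamma$, as a planar graph, with a member of $\cN$. Each member occurs exactly once, because planar graphs have no nontrivial automorphisms. Hence $Z_\nu(E_\nu)=\sum_{\Gamma\in\cN}\pm\gamma_\Gamma$, which is odd by Lemma \ref{cycle}.

Now let $\varepsilon=1$, and transport the comparison map and the propagators by the rotation through $\theta_0$. Each configuration space becomes the product of $S^1$ with the previous one. The forms $\omega_e$ are pulled back from the second factor, and $\vartheta_\Gamma$ is $d\theta_0$ plus a form pulled back from it. So the values are unchanged.

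Finally, by Proposition \ref{brunnian} the classifying map of $E_{\nu'}$ factors up to homotopy through
$$B/(B'\times Y)=B'_+\wedge S^{k_0(n-3)}.$$
Since $B'$ is a product of spheres and $k_0(n-3)\ge1$, this space is homotopy equivalent to a wedge of spheres. One has dimension $m$, and the others have smaller dimension. Orient the top sphere so that $B$ maps to it with degree one, and let $\sigma_{\nu'}$ be its class in $\pi_mB\cG$. The bordism group of a wedge is generated by those of the summands, so Proposition \ref{bordism} gives $Z_\nu(\sigma_{\nu'})=Z_\nu(E_{\nu'})$ for all $\nu$.
\end{proof}

\section{Homeomorphisms of $S^1\times D^{n-1}$}\label{homeo}

A homeomorphism does not act on the boundary of $C(E)$. We get around this by first pushing $C(E)$ slightly off its boundary. This is harmless because Lemma \ref{directions}(i) allows edges of length zero.

\begin{prop}\label{vanish}
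Let $E$ be a smooth bundle with structure group $\cG$ over a closed oriented $m$-manifold. If $E$ is trivial as a bundle with structure group $\Homeo(S^1\times D^{n-1})$, then $Z_{\gamma,a}(E)=0$.
\end{prop}

\begin{proof}
A trivialization lifts to a comparison map $\Phi:\tilde E\to\R^n$ that is a homeomorphism on each fibre. The map $g_\Phi$ is defined and continuous away from the compact set $Q_0$ of boundary points of $C(E)$ that lie over the closed solid torus. Using a collar, choose continuous maps $u_i:C(E)\to C(E)\setminus Q_0$ that are the identity outside a fixed compact set $Q\supset Q_0$ and converge uniformly to the identity. Put $g_i=g_\Phi\circ u_i$.

We claim that for large $i$ there is no labelled graph $\Gamma$ with a point $\bx\in C_\Gamma(E)$ such that $g_i(p_e(\bx))\in O_e$ for all $e$. Otherwise some $\Gamma$ has such points $\bx_i$ for infinitely many $i$. By Lemma \ref{compact}, applied to $\Phi$ and $Q$, a subsequence converges to a point $\bx$. Put $y_v=\Phi(x_v)$ for this limit. If $p_e(\bx)$ is an interior point of $C(E)$, then $g_\Phi(p_e(\bx))\in O_e$ by continuity. If it is a boundary point, then $y_{e^+}+\rho(e)\bt=y_{e^-}$. In either case
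$$y_{e^+}+\rho(e)\bt-y_{e^-}\in[0,\infty)\cdot O_e .$$
This contradicts Lemma \ref{directions}(i) for the set of all vertices, and proves the claim.

Fix such an $i$ and a smooth comparison map $h$. The difference $h-\Phi$ is bounded and vanishes far from the axis, so the distance between $g_h$ and $g_i$ tends to zero at infinity in $C(E)$. We can therefore approximate $g_i$ uniformly by a smooth map $g:C(E)\to S^{n-1}$ that equals $g_h$ outside a compact set. The forms $g^*\lambda_e$ are propagators. If the approximation is close enough, $g^*\lambda_e$ is supported in $g_i^{-1}(O_e)$. By the claim, every integrand in the definition of $Z_{\gamma,a}(E)$ then vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $m$ as in \eqref{m}. Suppose a finite sum $\sigma=\sum c_\nu\sigma_\nu\in\pi_{m-1}\cG$, with integer coefficients, becomes trivial in $\pi_{m-1}\Homeo(S^1\times D^{n-1})$. The corresponding bundle over $S^m$ is then topologically trivial. By Proposition \ref{vanish} and Theorem \ref{smooth},
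$$0=Z_\nu(\sigma)=c_\nu Z_\nu(\sigma_\nu)$$
for every $\nu$, so every $c_\nu$ is zero. Thus the images of the $\sigma_\nu$ are linearly independent. When $m=1$ the groups in the theorem are abelian for the same reason as $\pi_0\cG$.
\end{proof}

\section{Automorphisms of hyperbolic and negatively curved manifolds}\label{hyp}

The argument in this section is the covering space argument of Budney and Gabai \cite[\S5]{BG2}. In variable curvature it uses the compactification of Farrell and Ontaneda \cite{FO}, as in Niu \cite{Niu}. We give it in a form that applies to families and allows cusps.

Let $N$ be as in Theorem \ref{hyperbolic}, and give $\Homeo(N)$ the compact-open topology. Let $H\subset\pi_1N$ be the stabilizer of a lift of a closed geodesic. This group is infinite cyclic, and $gHg^{-1}\cap H$ is trivial for $g\notin H$. Since $N$ is orientable, a generator of $H$ is represented by the core of a smoothly embedded $S^1\times D^{n-1}\subset N$.

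\begin{thm}\label{inject}
Extension by the identity, $\Homeo(S^1\times D^{n-1})\to\Homeo(N)$, is injective on $\pi_i$ for every $i\ge0$.
\end{thm}

\begin{proof}
Let $\hat N=\tilde N/H$. The normal exponential map of its closed geodesic identifies $\hat N$ with $S^1\times\R^{n-1}$. Let $\bar N\cong S^1\times D^{n-1}$ be the radial compactification. The curvature is bounded above by a negative constant, so by Rauch comparison the diameter in $\bar N$ of a Riemannian ball of fixed radius tends to zero as its centre approaches $\partial\bar N$. A family of homeomorphisms of $\hat N$ with uniformly bounded displacement therefore extends continuously by the identity on $\partial\bar N$.

Let $(f_b)_{b\in S^i}$ be a based family in $\Homeo(S^1\times D^{n-1})$ whose image extends to a family $(f_b)_{b\in D^{i+1}}$ in $\Homeo(N)$. Lift this to homeomorphisms $\tilde f_b$ of $\tilde N$, starting with the identity at the base point. They commute with $\pi_1N$ and so descend to $\hat N$. Since $\pi_1N$ has trivial centre, for $b\in S^i$ the map $\tilde f_b$ is the lift that is the identity outside the preimage of the solid torus.

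We claim that the family on $\hat N$ extends by the identity to $\bar N$. If $N$ is closed, this follows from bounded displacement. Otherwise choose an invariant family of disjoint horoballs in $\tilde N=\mathbb H^n$ with cocompact complement. On that complement the $\tilde f_b$ move points at most some distance $R$. For one of the horoballs $\beta$, let $\beta^+$ be its closed $R$-neighbourhood. The complement of $\beta^+$ is connected, misses $\tilde f_b(\partial\beta)$, and contains images of points outside all the horoballs. Hence $\tilde f_b(\beta)\subset\beta^+$.

Let $x_p$ converge to a point $x$ of the sphere at infinity, and let $b_p\in D^{i+1}$. Passing to a subsequence, there are three cases. If the $x_p$ lie outside the horoballs, they are moved a bounded distance. If they lie in distinct horoballs $\beta_p$, the Euclidean diameters of the $\beta_p^+$ in the ball model tend to zero. If they lie in one horoball $\beta$, then $x$ is its centre, and $\tilde f_{b_p}(x_p)$ leaves every compact subset of $\beta^+$. In each case $\tilde f_{b_p}(x_p)\to x$. Since $\bar N$ is the quotient by $H$ of the closed ball minus the ends of the axis of $H$, the claim follows.

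So the lifted family over $S^i$ is null-homotopic in $\Homeo(\bar N)$. By the choice of $H$, the preimage of the solid torus in $\hat N$ has one compact component, which maps homeomorphically. The other components are copies of $\R\times D^{n-1}$. On these the family is the periodic lift $F_b$ of $f_b$, which we extend by the identity to $\R^n$. Deform it by the Alexander trick
$$x\longmapsto sF_b(x/s),\qquad 0<s\le1,$$
ending with the identity at $s=0$. These maps are supported in $\R\times D^{n-1}$, and their Euclidean displacement is at most a constant times $s$. Performed on all the noncompact components at once, the deformation has uniformly bounded displacement in $\hat N$, and so extends to $\bar N$.

It follows that $(f_b)$, placed in the compact component and extended by the identity, is null-homotopic in $\Homeo(\bar N)$. The core of this component is homotopic to the closed geodesic, hence isotopic to it as $n\ge4$. By uniqueness of tubular neighbourhoods, $\bar N$ is obtained from the component by adding a collar. Extension by the identity over a collar is a homotopy equivalence of homeomorphism groups, so $(f_b)$ is null-homotopic.
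\end{proof}

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
Elements of $\cG$ extend by the identity to diffeomorphisms of $N$. They are homotopic to the identity by the straight-line homotopy in $\R\times D^{n-1}$. By Theorem \ref{inject} and the proof of Theorem \ref{main}, the images of the $\sigma_\nu$ freely generate an abelian subgroup of $\pi_{m-1}\Diff_0(N)$ that injects into $\pi_{m-1}\Homeo_0(N)$.
\end{proof}

\end{document}
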